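\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsfonts,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\MM}{\mathbb M}
\newcommand{\ep}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\pa}{\partial}
\newcommand{\Om}{\Omega}
\newcommand{\one}{\mathbf 1}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\ls}{\lesssim}

\begin{document}
\title[A Rigid Body in a Vlasov Gas]{Approach to Rest of a Rigid Body in a Sea of Interacting Particles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A convex rigid body is thrown, with arbitrary velocity and spin, into an infinite Maxwellian gas in three dimensions. The particles reflect diffusely from the body and act on one another through a smooth mean field, which is either weak or of long range compared with the body. We prove that this free boundary problem has a unique global solution, that the field is Landau damped, and that the velocity and spin of the body equal $\Lambda t^{-3}+o(t^{-3})$. Without the interaction they are $O(t^{-4})$. We compute $\Lambda$ to leading order and show that there is no shape for which it vanishes identically. Thus an arbitrarily weak interaction changes the law of approach to equilibrium.
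\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A body that moves through a rarefied gas is slowed down by the particles that strike it. It also disturbs the gas, and the disturbance acts back on it at later times. The basic question about this free boundary problem is how fast the body settles to equilibrium.

For particles that do not interact, Caprino, Marchioro and Pulvirenti \cite{CMP} found the rate $t^{-d-2}$ in $d$ dimensions under specular reflection; see also \cite{CCM,Cav} and the book \cite{BCM}. Under diffuse reflection the rate is $t^{-d-1}$ \cite{ACMP}. Chen and Strauss \cite{CS1}, whose paper is our starting point, obtained all the rates $t^{-d-p}$, $0\le p\le2$, by varying the law of reflection. In these papers the body moves along a fixed line and starts close to its terminal velocity. The slow decay is caused entirely by particles that hit the body more than once.

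In \cite{CS1} uniqueness is left open, and interactions among the particles and electromagnetic forces are named among the effects that a realistic model must contain. Since then the particles have been subjected to a prescribed field \cite{CS2} and to scattering by a fixed background \cite{Ko}. Uniqueness has been proved for a free gas in one dimension \cite{IS}, and a piston that closes a finite slab of Boltzmann gas has been treated near equilibrium \cite{CDL}. We know of no result on the approach to equilibrium of a rigid body in a gas that generates its own field.

Here we treat such a gas. The body has all six degrees of freedom and its initial velocity is arbitrary. We find that the interaction changes the rate in three dimensions from $t^{-4}$ to $t^{-3}$, for the following reason. At time $t$ the momentum lost by the body is spread over a volume of order $t^3$. In a free gas, the only disturbed particles still near the body have speeds of order $1/t$, so their flux is of order $t^{-4}$. A mean field hands the disturbance on to particles of thermal speed that are heading toward the body, and the factor $1/t$ is lost.

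The decay of the field is a form of nonlinear Landau damping. In the whole space, with a screened interaction, it was proved by Bedrossian, Masmoudi and Mouhot \cite{BMM} and, by a Lagrangian method, by Han-Kwan, Nguyen and Rousset \cite{HNR}. Huang, Nguyen and Xu \cite{HNX} obtained sharp estimates in H\"older norms. Closest to our problem is the work of H\"ofer and Winter \cite{HW}, who follow a point charge through a screened plasma for as long as it stays faster than the particles. In our setting the perturbation of the gas is neither small nor continuous, because the body casts a sharp shadow.

We now state the problem. The body is $\Om(t)=X(t)+R(t)\Om$, where $\Om\subset\R^3$ is a compact convex set with nonempty interior and $C^2$ boundary, $X$ is the center of mass and $R$ is a rotation. Its velocity $V=\dot X$ and angular velocity $\omega$ form the vector $U=(V,\omega)\in\R^6$. For $\Xi=(\Xi_1,\Xi_2)\in\R^6$ let $u_\Xi(x)=\Xi_1+\Xi_2\times(x-X)$, so that $u=u_U$ is the velocity field of the body. Let $m>0$ be the mass, $\mathcal I$ the positive definite inertia tensor, and $\MM(t)=\operatorname{diag}(m,R\mathcal IR^T)$. Outside $\Om(t)$ the particle distribution satisfies the Vlasov equation
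\begin{equation}\label{vlasov}
\pa_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad E=-\nabla\phi,\quad\phi=w*\rho,\quad\rho=\one_{\Om^c(t)}\Big(\int f\,dv-1\Big).
\end{equation}
The pair potential has strength $\kappa\ge0$ and range $\lambda\ge1$:
\[
w(x)=\kappa\lambda^{-3}w_0(x/\lambda),\qquad w_0\text{ a real even Schwartz function},\quad\hat w_0\ge0,\quad\textstyle\int w_0=1.
\]
Let $M(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$. On $\pa\Om(t)$ let $n$ be the normal pointing into the gas, $\nu=(v-u)\cdot n$ and $\nu_\pm=\max(\pm\nu,0)$. The reflection is diffuse:
\begin{equation}\label{bc}
f=\sigma(t,x)M(v-u)\ \text{ for }\nu>0,\qquad\sigma=\sqrt{2\pi}\int\nu_-f\,dv.
\end{equation}
The body obeys the laws of Newton and Euler:
\begin{equation}\label{newton}
\frac d{dt}(\MM U)=F,\qquad\Xi\cdot F=-\int_{\pa\Om(t)}\int\nu\,(u_\Xi\cdot v)f\,dv\,dS+\int_{\Om(t)}E\cdot u_\Xi\,dx.
\end{equation}
Initially $f=M$, $X=0$, $R=I$ and $U=U_0$. In \eqref{vlasov} and \eqref{newton} the body takes part in the mean field exactly as the gas that it displaces would. Hence action equals reaction, and the uniform gas around a body at rest is an equilibrium.

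By a \emph{solution} we mean that $U$ is locally Lipschitz, $E$ is continuous, $\rho$ and $\sigma\ge0$ are bounded on bounded time intervals, $f$ is constant along characteristics between collisions, and the remaining relations in \eqref{vlasov}--\eqref{newton} hold. We write $\br x=1+|x|$. The constants below depend only on the body, on $w_0$ and on an arbitrary number $K_0$.

\begin{theorem}\label{ThEx}
For every $K_0$ there is $\delta_0>0$ with the following property. If $|U_0|\le K_0$, $\kappa\le K_0$ and
\begin{equation}\label{delta}
\delta:=\kappa\lambda^{-1/4}\le\delta_0,
\end{equation}
then the problem has exactly one solution on $[0,\infty)$. For a numerical constant $\ga>0$ it satisfies
\[
|E(t,x)|\le C\delta|U_0|\br x^{-1-\ga}(\br x+t)^{-2-\ga},\qquad|\sigma(t,x)-1|\le C|U_0|\br t^{-2-\ga}.
\]
\end{theorem}

\begin{theorem}\label{ThAs}
Under the same assumptions, $|U(t)|\le C|U_0|\br t^{-3}$ and the limit
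\[
\Lambda=\lim_{t\to\infty}t^3U(t)
\]
exists. If $\kappa=0$, then $|U(t)|\le C|U_0|\br t^{-4}$.
\end{theorem}

\begin{theorem}\label{ThCo}
There are explicit symmetric matrices $B>0$ and $Q\ne0$, depending only on $\Om$, such that
\[
\Lambda=\kappa\big(B^{-1}QB^{-1}\MM(0)U_0+o(|U_0|)\big)\qquad\text{as }\kappa+|U_0|\to0 .
\]
In particular, the exponent $3$ is sharp for every body. For the unit ball centered at its center of mass,
\[
\lim_{t\to\infty}t^3V(t)=\kappa\Big(\frac{5(6+\pi)}{3\sqrt{2\pi}\,(8+\pi)^2}\,mV(0)+o(|U_0|)\Big).
\]
\end{theorem}

Condition \eqref{delta} holds if the interaction is weak. It also holds for an interaction of any strength whose range is large enough, as for a grain much smaller than the Debye length. We treat neither singular potentials nor an external force on the body, and we allow only the reflection law \eqref{bc}. In the last two respects the setting of \cite{CS1} is more general than ours.

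In Section 2 we study the characteristics in a small decaying field and derive formulas for the force. Convexity enters through Lemma \ref{pre}, which shows that a particle can return to a slowly moving body only at a grazing angle. Section 3 gives local existence and uniqueness by a contraction. We borrow from \cite{IS} the idea of comparing particles that have the same precollision time, rather than the same velocity.

Section 4 concerns the motion of the body. The entropy produced at the wall, which is nonnegative by the inequality of Darroz\`es and Guiraud \cite{DG}, turns out to control $\int|U|^2dt$. This is what permits large data, and it leads to the preliminary rate $t^{-2-\ga}$.

Section 5 contains the main estimates of the field. As in \cite{HNR,HW}, we separate the linear response of the gas from a source, and as in \cite{HNX} we use a fractional amount of regularity. Dispersion alone gives $E=O(t^{-3})$, which just fails to close the argument. The missing power of $t$ comes from Lemma \ref{bdry}: the shadow of the body is regular on average because few particles graze it.

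Theorems \ref{ThEx} and \ref{ThAs} are proved in Section 6. To reach the rate $t^{-3}$ we measure the incident particles in a weak norm, in which the late-time problem is a contraction. In Section 7 we compute $\Lambda$.

\section{Force on the Body}

\subsection{The Characteristics}

The symbol $\ls$ hides a constant of the kind described above, in particular one independent of $\kappa$ and $\lambda$. We write $G(v)$ for a Gaussian $e^{-c|v|^2}$ in which $c>0$ may decrease from one occurrence to the next. Thus $G$ absorbs powers of $\br v$ and bounded shifts of $v$. For a function $\psi$ on $\R^3$ and $r>0$ we put $\psi_r(x)=r^{-3}\psi(x/r)$. The number $\ga\in(0,\frac1{24})$ is fixed in the proof of Lemma \ref{bdry}. Let
\[
W(t,x)=\br x^{-1-\ga}(\br x+t)^{-2-\ga},\qquad D(t,x)=\frac{\br t^{2\ga}}{(\br x+t)^{3+2\ga}},\qquad\xi(t,x)=\frac{\br x}{\br x+t}.
\]
Then $W=\br t^{-2\ga}\xi^{-1-\ga}D$, $\br t^{-1}\le\xi\le1$ and $\|W(t)\|_{L^1}\ls\br t^{-2\ga}$.

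\begin{definition}
A continuous field $E$ is \emph{$\ep$-admissible} if $|\nabla_x^iE|\le\ep W$ for $0\le i\le3$.
\end{definition}

In this section $E$ is $\ep$-admissible with $\ep\le\ep_0$ small, and $U$ is bounded and locally Lipschitz. The characteristics $\dot Y=P$, $\dot P=E(\tau,Y)$ are continued through the body. Consider the one that ends at $(t,x,v)$, and put
\[
\ell(\tau)=x-(t-\tau)v,\qquad I_i=\int_0^t\br\tau^iW(\tau,\ell(\tau))\,d\tau\quad(i=0,1).
\]
Since $W\le\br\tau^{-2-\ga}$, we have $|Y-\ell|\ls\ep$. Hence $W(\tau,Y)$ and $W(\tau,\ell)$ are comparable, and
\begin{equation}\label{char}
|P(\tau)-v|\ls\ep I_0,\qquad|Y(\tau)-\ell(\tau)|\ls\ep I_1\qquad(0\le\tau\le t).
\end{equation}
Moreover,
\begin{equation}\label{lines}
\int GI_0\,dv\ls\br t^{-2-\ga}\ \text{ for all }x,\qquad I_i\ls\br v^2\br{tv}^{i-2-\ga}\ \text{ for bounded }x.
\end{equation}
Indeed, in the first bound the times $\tau<t/2$ contribute $\br t^{-3}\int_0^t\|W(\tau)\|_{L^1}d\tau$, and the others contribute $\br t^{-2-\ga}\int\br{t-\tau}^{-1-\ga}d\tau$. In the second, $\br\ell$ is comparable to $\br{tv}$ for $\tau<t/2$. For $\tau>t/2$ we use $\int_0^t\br{qv}^{-1-\ga}dq\ls t/\br{tv}$ and $\br{tv}\le\br t\br v$.

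\begin{lemma}\label{two}
For $s<t$, exactly one characteristic joins $(s,y)$ to $(t,x)$. Let $v^*$ and $v^{**}$ be its initial and final velocities, and let $J=\det\nabla_xv^*$. Put
\[
\bar v=\frac{x-y}{t-s},\quad\theta=\frac{\tau-s}{t-s},\quad\ell(\tau)=(1-\theta)y+\theta x,\quad\Theta_i=\int_s^t\br{\tau-s}^iW(\tau,\ell(\tau))\,d\tau .
\]
Then $\Theta_0\ls\br s^{-1}$, $\Theta_1\ls1$, $|\nabla_xY|\ls\theta$, $|\nabla_xP|\ls(t-s)^{-1}$, and
\begin{gather*}
|v^*-\bar v|+|v^{**}-\bar v|\ls\ep\Theta_0,\qquad(t-s)|v^{**}-\bar v|+|(t-s)\nabla_xv^*-I|\ls\ep\Theta_1,\\
(t-s)^2|\nabla_x^2v^*|\ls\ep\Theta_2 .
\end{gather*}
\end{lemma}

\begin{proof}
The path solves $Y(\tau)=\ell(\tau)-\int_s^t\mathsf g(\tau,\tau')E(\tau',Y(\tau'))d\tau'$, where $\mathsf g$ is the Dirichlet Green function of $[s,t]$. Since $0\le\mathsf g\le\min(\tau,\tau')-s$, this is a contraction and $|Y-\ell|\ls\ep$. We also have $\mathsf g(\tau,\tau')\theta(\tau')\le\theta(\tau)(\tau'-s)$. Differentiating the equation and dividing by $\theta$, we get $|\nabla_xY|\ls\theta$ and $|\nabla_x^2Y|\ls\ep\theta\,\Theta_2/(t-s)$. The remaining estimates follow from
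\[
v^*=\bar v-\int_s^t(1-\theta)E(\tau,Y)d\tau,\qquad v^{**}=\bar v+\int_s^t\theta E(\tau,Y)d\tau,\qquad\dot P=E(\tau,Y).\qedhere
\]
\end{proof}

\subsection{Flux through the Wall}

The flow preserves $dx\,dv$, and the measure that it carries through the wall is $|\nu|\,dv\,dS\,dt$. Among the characteristics that end at a fixed $(t,x)$ we have $dv^{**}=J\,dy$ at a fixed time $s$, by Liouville's theorem, and therefore $dv^{**}=|\nu|J\,dS\,ds$ on the wall. By Sard's theorem, in both families almost every characteristic crosses the wall transversally. Let $\mathcal D=\pa_t+v\cdot\nabla_x+E\cdot\nabla_v$. Integration along the characteristics gives Green's formula
\begin{equation}\label{green}
\mathcal D(\one_{\Om^c}\beta)=\one_{\Om^c}\mathcal D\beta+\nu\beta\,dS
\end{equation}
for any $\beta(f,t,x,v)$ that is continuous in $f$ and $C^1$ in the other variables. Since \eqref{bc} implies $\int\nu f\,dv=0$, mass is conserved:
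\begin{equation}\label{mass}
\pa_t\rho+\nabla\cdot j=0,\qquad j=\one_{\Om^c}\int vf\,dv+\one_\Om u .
\end{equation}

Let $f^\circ(t,x,v)=M(P(0))$ be the distribution that the same field would produce if there were no wall. Put
\[
g=\one_{\Om^c}(f-f^\circ),\qquad a=\nu(f-f^\circ),\qquad a^+=\nu_+\big(\sigma M(v-u)-f^\circ\big).
\]
By \eqref{green}, $\mathcal Dg=a\,dS$. On the other hand, $g$ is equal to its value just after the last collision, and it vanishes if there was none. So for almost every $x$ we have the two formulas
\begin{align}
\int\varphi(v)g(t,x,v)\,dv&=\int_0^t\int_{\pa\Om(s)}\varphi(v^{**})\,a(s,y,v^*)\,J\,dS\,ds\label{duh}\\
&=\int_0^t\int_{\pa\Om(s)}\varphi(v^{**})\,a^+(s,y,v^*)\,\chi J\,dS\,ds.\label{last}
\end{align}
Here $\chi=1$ if the path avoids the body during $(s,t)$, and $\chi=0$ otherwise. Formula \eqref{last} also holds for the incident particles at a point $x$ of the wall.

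\subsection{Precollisions}

An incident particle $(t,x,v)$, with $x\in\pa\Om(t)$ and $\nu<0$, has a \emph{precollision} if its characteristic met the body before. We denote by $s<t$ the last time at which it did so.

\begin{lemma}\label{pre}
With constants that depend on $\sup|U|$, a particle with a precollision satisfies
\begin{align}
(t-s)|v|&\le C+\textstyle\int_s^t|U|,\label{preA}\\
|\nu|&\ls\br v\textstyle\int_s^t|U|+\sup_{[s,t]}|U|+\ep\br s^{-1-\ga},\label{preB}\\
|\nu|&\ls\br v(t-s)+\operatorname{osc}_{[s,t]}U\qquad\text{if }t-s\le1.\label{preC}
\end{align}
\end{lemma}

\begin{proof}
The path stays within $C\ep$ of $\ell$, and its ends lie on the body. This gives \eqref{preA}, and also $|Y-X|\ls1+\int_s^t|U|$ on $[s,t]$. Let $x(\tau)$ be the material point that is at $x$ at time $t$, let $n(\tau)$ be its normal, and let $\psi=(Y-x(\tau))\cdot n(\tau)$. Then
\[
\dot\psi=\big(P-V-\omega\times(Y-X)\big)\cdot n(\tau).
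\]
We have $\psi(t)=0$ and $\dot\psi(t)=\nu<0$, while $\psi(s)\le0$ by convexity. Hence $\dot\psi(\tau)\ge0$ for some $\tau\in(s,t)$, and $|\nu|\le|\dot\psi(t)-\dot\psi(\tau)|$. Both \eqref{preB} and \eqref{preC} follow, because $|\dot n|\le|U|$ and $|\dot P|\le\ep\br\tau^{-2-\ga}$.
\end{proof}

\subsection{Force without Recollisions}

Let $\sigma_0$ and $F_0$ be the values that $\sigma$ and $F$ would take if the incident distribution were $M$ and there were no field. This is the analogue of the fictitious force of \cite{CS1}. Clearly
\begin{equation}\label{rem}
|F-F_0|+|\sigma-\sigma_0|\ls\mathcal R(t):=\|E(t)\|_\infty+\sup_{x\in\pa\Om(t)}\int\br v\,\nu_-|f-M|\,dv .
\end{equation}

\begin{lemma}\label{fict}
For bounded $U$ we have $U\cdot F_0\le-c|U|^2$. Moreover $\sigma_0=1+\sqrt{\pi/2}\,u\cdot n+O(|U|^2)$ and $F_0=-B(t)U+O(|U|^2)$, where $B(t)$ is the positive definite matrix given by
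\begin{align*}
\Xi\cdot B(t)U&=\int_{\pa\Om(t)}\int(v\cdot n)_+M\,(u_\Xi\cdot v)\,u\cdot\big(v+\sqrt{\pi/2}\,n\big)\,dv\,dS\\
&=\frac1{\sqrt{2\pi}}\int_{\pa\Om(t)}\Big[u_\Xi\cdot u+\Big(1+\frac\pi2\Big)(u_\Xi\cdot n)(u\cdot n)\Big]dS .
\end{align*}
\end{lemma}

\begin{proof}
Write $u=u_nn+u_{\tan}$. Then $\sigma_0=\sqrt{2\pi}\int(u_n-v_1)_+M\,dv>0$. The pressure $\mathsf p=\int(u_n-v_1)_+^2M\,dv+\sigma_0/2$ has a positive derivative in $u_n$ and equals $1$ at $u_n=0$. Since $\int u_\Xi\cdot n\,dS=0$, we find
\[
\Xi\cdot F_0=-\int_{\pa\Om(t)}u_\Xi\cdot\big[(\mathsf p-1)n+(2\pi)^{-1/2}\sigma_0u_{\tan}\big]dS .
\]
The assertions follow from this formula and from $\int|u|^2dS\ge c|U|^2$.
\end{proof}

The matrix $B$ in Theorem \ref{ThCo} is $B(0)$.

\section{Iteration Scheme}

In this section the constants may also depend on the length of the time interval and on bounds for $U$, $\dot U$ and $\sigma$.

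\subsection{Grazing Particles}

Let $d$ be the distance to the body, extended to its interior as a negative $C^2$ function that moves with it. Along a characteristic, $\dot d=(P-u)\cdot\nabla d$ and $|\ddot d|\ls(\br P+|Y|)^2$.

Let $d_1,d_2$ be the values of $d$ along two paths on $[s,t]$ that start on the wall. Suppose that the first avoids the body during $(s,t)$ and the second does not. If $d_2(t)\ge0$, then $d_2$ has a nonpositive minimum at an interior point. Therefore
\begin{equation}\label{alt}
\begin{gathered}
\text{either}\quad d_1\le\sup|d_1-d_2|\ \text{ and }\ |\dot d_1|\le\sup|\dot d_1-\dot d_2|\ \text{ at some point},\\
\text{or}\quad d_2(t)<0\ \text{ and }\ d_1(t)\le\sup|d_1-d_2|.
\end{gathered}
\end{equation}

A \emph{flight} is a characteristic that leaves the wall at $(s,y,v)$, followed until its next collision or until a fixed time $T$, whichever comes first.

\begin{lemma}\label{graze}
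Let $0<\eta<1$. The flights that contain a point where $d\ls\eta$ and $|\dot d|\ls\br v^2\sqrt\eta$, or that reach the time $T$ with $d\ls\eta$, have measure $O(\eta)$ with respect to $G(v)\nu_+\,dv\,dS\,ds$.
\end{lemma}

\begin{proof}
Distinct flights are disjoint in phase space. So for the second kind the claim follows from Liouville's theorem. Consider the first kind, and note that $|\ddot d|\ls\br v^2$ on a flight. If the flight lasts less than $\sqrt\eta$, it starts with $\nu\ls\br v^2\sqrt\eta$, and such flights have measure $O(\eta)$. Otherwise it spends a time $\sqrt\eta/2$ in the set $\{d\ls\br v^2\eta,\ |\dot d|\ls\br v^2\sqrt\eta\}$, whose measure with respect to $G\,dt\,dx\,dv$ is $O(\eta^{3/2})$.
\end{proof}

\subsection{The Contraction}

\begin{lemma}\label{local}
A solution on $[0,t_0]$, $t_0\ge0$, whose field is $\ep_0/2$-admissible extends to $[0,t_0+h]$ with an $\ep_0$-admissible field. The number $h>0$ depends only on bounds for $t_0$ and for $U,\dot U,\sigma$ on $[0,t_0]$. Any two extensions agree near $t_0$.
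\end{lemma}

\begin{proof}
Let $\mathcal W$ be the family of continuous extensions $(U,E)$ such that, for $t_0\le t\le t_0+h$,
\[
|\dot U|\le L,\qquad|\nabla^i(E(t)-E(t_0))|\le L(t-t_0)W(t_0,\cdot)\quad(0\le i\le3),
\]
the highest derivatives being taken in the weak sense. It is complete for the distance $\Delta=\sup_t(|U_1-U_2|+\|E_1-E_2\|_{C^1})$, and $\Delta\ls h$. Its fields are $\ep_0$-admissible if $h$ is small.

Given $(U,E)\in\mathcal W$, condition \eqref{bc} is a linear equation for $\sigma$ on $[t_0,t_0+h]$. By \eqref{preC}, the precollisions after $t_0$ contribute a positive operator of norm $O((Lh+h)^2)$ on bounded functions. So there is a unique bounded solution $\sigma\ge0$, and its bound is independent of $L$ when $Lh$ is small. The same is true of the bounds $|F|\ls1$ and $|j|\ls W$. The latter holds because $|f^\circ-M|\ls GI_0$, while $|g|\ls G$ and $g=0$ unless $|x|\ls\br v$. We define a new pair by integrating
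\[
\tfrac d{dt}(\MM\tilde U)=F,\qquad\pa_t\tilde E=\nabla\nabla\cdot(w*j)
\]
from $t_0$. If $L$ is large and then $h$ is small, the new pair lies in $\mathcal W$. By \eqref{mass}, a fixed point is a solution.

Take two elements of $\mathcal W$ and identify corresponding material points of the two bodies. These points are $O(\eta)$ apart, where $\eta=h\Delta$. Note that $\Delta\ls\sqrt\eta$. The two functions $f^\circ$ differ by $O(\Delta G)$. Thus, to compare $\sigma$ and $F$, it suffices to compare the integrals \eqref{last} with $\varphi=\nu_-$ and $\varphi=\nu_-v$.

We compare the paths that join the same two material points at the same times $s<t$. The vector $x-y$ is the sum of a chord of $\Om(t)$ and the time integral of the velocity of the point $y$. Hence $|\bar v_1-\bar v_2|\ls\br{\bar v}\Delta$. By the integral equation in Lemma \ref{two}, the two paths differ by $O(\eta)$, their velocities by $O(\br{\bar v}\Delta)$, and the numbers $(t-s)^3J$ by $O(\Delta)$.

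Where $\chi_1=\chi_2=1$, Rolle's theorem applied to $d$ shows that $\nu=O((t-s)\br{\bar v}^2)$ at both ends. There the integrands differ by at most
\[
C\big(\Delta+|\sigma_1-\sigma_2|(s,y)\big)(t-s)G_{t-s}(x-y),
\]
and the surface integral of $(t-s)G_{t-s}$ in either variable is bounded. Where $\chi_1\ne\chi_2$, the unobstructed path is a flight that satisfies the first alternative of \eqref{alt}. After integration over $(t,x)$, these paths contribute $O(\eta)$ by Lemma \ref{graze}. Therefore, with $L^1$ norms over $t_0\le t\le t_0+h$ and over the wall,
\[
\|\sigma_1-\sigma_2\|_{L^1}+\|F_1-F_2\|_{L^1}\ls h\Delta+h\|\sigma_1-\sigma_2\|_{L^1}.
\]
The last term is absorbed, and $|\tilde U_1-\tilde U_2|\ls h\Delta$.

For the field we must compare $\iint\psi(x)vg\,dx\,dv$ for $\|\psi\|_{C^1}\le1$, since the other terms of $j$ differ by $O(\Delta)$ in $L^1+L^\infty$. This integral equals $\int_0^t\iint a^+\chi\,\psi(Y(t))P(t)\,dv\,dS\,ds$. We compare the paths that leave the same material point at the same time with the same velocity. They differ by $O(\eta)$, so \eqref{alt} and Lemma \ref{graze} apply again, and the difference is $O(\Delta+\|\sigma_1-\sigma_2\|_{L^1})$. Hence $\|\tilde E_1-\tilde E_2\|_{C^1}\ls h\Delta$, and the map is a contraction for small $h$.

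Finally, any extension that is a solution has a bounded current, so its field is Lipschitz in time with values in $C^3$. For a short time it therefore satisfies the above bounds with some $L$ and with $W$ replaced by $\br t^{-2-\ga}$. The contraction estimate used no more than that, and uniqueness follows.
\end{proof}

\section{Motion of the Body}

In Sections 4 and 5 we consider a solution on an interval $[0,T]$, with $|U_0|\le K_0$ and an $\ep$-admissible field, $\ep\le\ep_0(K_0)$. The constants do not depend on $T$. We put
\[
A=|U_0|+\ep .
\]

\subsection{Entropy}

\begin{lemma}\label{entropy}
We have $\sup|U|^2\ls A$ and $\int_0^T|U|^2dt\ls1$. Moreover $U$ has a modulus of continuity that depends only on $K_0$ and the body.
\end{lemma}

\begin{proof}
Let $\Phi(f|M)=f\log(f/M)-f+M$ and
\[
\mathcal E=\tfrac12U\cdot\MM U+\int_{\Om^c}\int\Phi(f|M)\,dv\,dx .
\]
The integral converges, because $|f-M|\le C_T\br x^{-3}G$ and $|f/M-1|\le C_T\br x^{-3}e^{C|v|}$ for particles that have not collided. We apply \eqref{green} to $\Phi(f|M)$, for which $\mathcal D\Phi=E\cdot v(f-M)$. On the wall we write
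\[
\log\frac fM=\log\frac f{\sigma M(v-u)}+\log\sigma+u\cdot v-\frac{|u|^2}2 .
\]
We use $\int\nu f\,dv=0$, $\iint\nu M\,dv\,dS=0$ and $\frac d{dt}\frac12U\cdot\MM U=U\cdot F$. The result is
\begin{equation}\label{H}
\dot{\mathcal E}+\int_{\pa\Om}\int\nu_-\Phi\big(f|\sigma M(v-u)\big)\,dv\,dS=\int_{\Om^c}\int E\cdot v(f-M)\,dv\,dx+\int_\Om E\cdot u\,dx .
\end{equation}
Young's inequality reads $b(f-M)\le\Phi(f|M)+M(e^b-1-b)$. We take $b=\ep^{-1}\br t^{3/2}E\cdot v$ and note that $\|W(t)\|_{L^2}\ls\br t^{-3/2}$. This bounds the right side of \eqref{H} by $C\ep\br t^{-3/2}(1+\mathcal E)$. Hence $\mathcal E\ls A$, and the time integral of the wall term is bounded.

By \eqref{preA} and \eqref{preB}, every particle with a precollision has $|\nu|\le C$. So for a large constant $L$, the ball $\mathcal B=\{|v+Ln|\le1\}$ consists of velocities with $\nu\le-1$ and no precollision. On it $f=f^\circ$, and $\int_{\mathcal B}|f-M|\,dv\ls\br t^{-2-\ga}$ by \eqref{lines}. For bounded $u$,
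\[
\inf_{\sigma\ge0}\int_{\mathcal B}\big(\sqrt{M}-\sqrt{\sigma M(v-u)}\big)^2dv\ge c\inf_{b\in\R}\int_{\mathcal B}(e^{-u\cdot v/2}-b)^2dv\ge c|u|^2 .
\]
Since $\Phi(f_1|f_2)\ge(\sqrt{f_1}-\sqrt{f_2})^2$, the wall term in \eqref{H} is at least $c|U|^2-C\br t^{-2-\ga}$. This proves $\int|U|^2dt\ls1$.

For the last assertion, fix $t_0$, a small $h$, and the time-independent rigid field $b(x)=u_\Xi(t_0,x)$ with $|\Xi|=1$. Write $b=u_{\Xi(t)}(t,\cdot)$. Then $\Xi(t)$ is Lipschitz and $\frac d{dt}(\Xi(t)\cdot\MM U)=\Xi(t)\cdot F$. Let $\varphi(x)$ be a cutoff that equals $1$ within a distance $\sqrt h$ of $\Om(t_0)$ and $0$ beyond $2\sqrt h$. For $|t-t_0|\le h$, \eqref{green} and \eqref{newton} give
\[
\frac d{dt}\Big(\Xi(t)\cdot\MM U+\int_{\Om^c}\int\varphi\,(b\cdot v)f\,dv\,dx\Big)=O(h^{-1/2}),
\]
because $\mathcal E$ bounds the local mass and energy of the gas. The double integral extends over a volume $O(\sqrt h)$. By Young's inequality it is at most $C(L^{-1}+\sqrt h\,e^{CL^2})$ for every $L\ge1$. Thus the oscillation of $\Xi(t)\cdot\MM U$ tends to zero with $h$, uniformly in $t_0$.
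\end{proof}

\subsection{A Preliminary Rate}

\begin{lemma}\label{decay}
The function $\alpha(t)=|U(t)|+\sup_x|\sigma(t,x)-1|$ satisfies $\alpha(t)\ls A\br t^{-2-\ga}$. If $\ep=0$, then $\alpha(t)\ls A\br t^{-4}$.
\end{lemma}

\begin{proof}
Let $\mu_{t,x}$ be the measure $\nu_-e^{-|v|^2/8}dv$, restricted to the velocities that have a precollision. For these $f=\sigma M(P(s)-u)$, with $\sigma$ and $u$ taken at the precollision. For the other incident velocities $f=M(P(0))$. By \eqref{char} and \eqref{lines},
\begin{equation}\label{R}
\mathcal R(t)\ls\ep\br t^{-2-\ga}+\sup_x\int\alpha(s)\,d\mu_{t,x}.
\end{equation}
By \eqref{rem} and Lemma \ref{fict}, $\alpha\ls|U|+\mathcal R$ and
\begin{equation}\label{al}
\alpha(t)\ls|U_0|e^{-ct}+\mathcal R(t)+\int_0^te^{-c(t-\tau)}\mathcal R(\tau)\,d\tau .
\end{equation}

Lemma \ref{entropy} gives $\int_s^t|U|\ls\sqrt{t-s}$. So by \eqref{preA},
\begin{equation}\label{old}
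\mu_{t,x}\{t-s\ge r\}\ls\br r^{-3/2}.
\end{equation}
Fix $\mu_0>0$, small compared with the constants in \eqref{R} and \eqref{al}. By \eqref{preC} and the uniform continuity of $U$, there is $h\in(0,1)$ such that $\mu_{t,x}\{t-s\le h\}\le\mu_0$. Call a time $t$ \emph{quiet} if $|U|\le\eta$ on $[t-L,t]\cap[0,T]$. We choose $L$ large and then $\eta$ and $\ep_0$ small. By \eqref{old} and \eqref{preB}, the total mass of $\mu_{t,x}$ is then at most $\mu_0$ at every quiet time. By Lemma \ref{entropy}, at most $N_0$ of the intervals $[ih,(i+1)h]$ contain a time that is not quiet, where $N_0$ is a constant.

\emph{Boundedness.} Let $\alpha_i=\sup_{[0,ih]}\alpha$. By \eqref{R} and $\alpha\ls1+\mathcal R$, we always have $\alpha_{i+1}\le C+C\alpha_i+\frac12\alpha_{i+1}$. If all of $[ih,(i+1)h]$ is quiet, then $\alpha_{i+1}\le\max(\alpha_i,C+\frac12\alpha_{i+1})$. Hence $\alpha\ls1$. If $A$ is small, then every time is quiet, and \eqref{R} and \eqref{al} give $\sup\alpha\le CA+\frac12\sup\alpha$. Thus $\alpha+\mathcal R\ls A$ in all cases.

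\emph{Decay.} Suppose that all the times in $[t_1,t_2]$ are quiet, where $t_1\ge1$. On this interval, with $b=3/2$,
\begin{equation}\label{Rb}
\mathcal R(t)\le CA\br t^{-b}+C\mu_0\sup_{[t/2,t]}\alpha .
\end{equation}
We insert this into \eqref{al} and absorb the last term into $\sup_{t\le t_2}\br t^b\alpha(t)$. We obtain
\begin{equation}\label{ab}
\alpha(t)\le C_1A\,(t_1/\br t)^b\qquad(t\le t_2),
\end{equation}
with $C_1$ independent of $t_1$ and $t_2$. Choose $K_1\ge2$ such that $C_1(K_0+1)(2/K_1)^{3/2}\le\eta/2$. If $T\le2LK_1^{2N_0+1}$ there is nothing to prove. Otherwise, for one of the numbers $t_1=2LK_1^{2i}$, $0\le i\le N_0$, the whole interval $[t_1,K_1t_1]$ is quiet. Let $[t_1,t_2]$ be its maximal quiet extension. By \eqref{ab}, $|U|\le\eta/2$ on $[t_2/2,t_2]$, and so $t_2=T$ by continuity.

It follows that $\int|U|\,dt\ls A$. By \eqref{preA}, a precollision at a time $s\le t/2$ now forces $t|v|\ls1$ and $|\nu|\ls1/t$. These particles have $\mu_{t,x}$-measure $O(t^{-4})$. So \eqref{Rb} and \eqref{ab} hold with $b=2+\ga$, and with $b=4$ if $\ep=0$.
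\end{proof}

In particular, the body stays in a fixed ball and $|\dot U|\ls A\br t^{-2-\ga}$.

\begin{corollary}\label{source}
For bounded $x$ we have $|f^\circ-M|\ls\ep\br{tv}^{-2-\ga}G$. On the wall, $|f-M|\ls A\br{tv}^{-2-\ga}G$ and
\[
|a|\ls A\br t^{-2-\ga}\big(|v|+\br t^{-1}\big)^{-1-\ga}G .
\]
\end{corollary}

\begin{proof}
The first bound follows from \eqref{char} and \eqref{lines}. So does the second, with Lemma \ref{decay}, except for particles with a precollision before $t/2$. For those, $\br{tv}\ls1$ and $|f-M|\ls AG$. Finally, $|\nu|\ls|v|+\br t^{-1}\le\br v\br{tv}/\br t$.
\end{proof}

\section{Main Estimates of the Field}

Since $\mathcal D(f^\circ-M)=E\cdot vM$, the linear response of the gas to the field is
\[
\rho_L(t,x)=\int_0^t\int E(s,x-(t-s)v)\cdot vM(v)\,dv\,ds .
\]
We define the source by $S=\rho-\rho_L$. By \eqref{mass} and \eqref{duh}, $\pa_tS+\nabla\cdot j_S=0$, where
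\begin{equation}\label{S}
S=N+\rho_b-\one_\Om\int(f^\circ-M)\,dv,\qquad j_S=j_N+j_b+\one_\Om\Big(u-\int vf^\circ dv\Big).
\end{equation}
Here $\rho_b$ and $j_b$ are given by \eqref{duh} with $\varphi=1$ and $\varphi=v$, and
\[
N=\int_0^t\int E(s,y)\cdot\big[v^*M(v^*)J-\bar vM(\bar v)(t-s)^{-3}\big]dy\,ds .
\]
The current $j_N$ is the same integral with the two terms multiplied by $v^{**}$ and $\bar v$, respectively. We call the time $s$ \emph{early} if $t\ge4$ and $s\le t/2$, and \emph{late} otherwise. The corresponding parts of these integrals carry the superscripts $e$ and $l$.

\subsection{The Nonlinear Response}

\begin{lemma}\label{nonlin}
We have
\[
|N^e|\ls\ep^2\br t^{2\ga}W,\qquad|\nabla N^e|\ls\ep^2\br t^{-\ga}W,\qquad|N^l|+|j_N^l|\ls\ep^2\br t^{-3\ga}D .
\]
The contribution of an early time $s$ to $j_N$ is $O(\ep^2\br s^{-1-2\ga}\xi^\ga D)$.
\end{lemma}

\begin{proof}
On the segment $\ell$ we have $1+|x|/\br t\le\br{\bar v}(1+|\ell|/\br\tau)$. Therefore
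\begin{equation}\label{transfer}
W(\tau,\ell)\ls\br{\bar v}^4\br t^3D(t,x)\,\br\tau^{-2-\ga}\big(\br\ell^{-1-\ga}+\br\tau^{-1-\ga}\big).
\end{equation}
By Lemma \ref{two}, the integrands of $N$ and $j_N$ are $O(\ep^2W(s,y)G_{t-s}(x-y)\Theta_1)$.

For late $\tau$, \eqref{transfer} shows that $v\mapsto W(\tau,x-(t-\tau)v)$ has norm $O(\br t^{1-\ga}D\br{t-\tau}^{-1-\ga})$ in $L^2(G\,dv)$. By the Cauchy--Schwarz inequality and $D\le\br t^{-3}$,
\[
|N^l|+|j^l_N|\ls\ep^2\br t^{2-2\ga}D^2\int_0^t\int_s^t\br{t-s}^{-\ga}\br{t-\tau}^{-1-\ga}d\tau\,ds\ls\ep^2\br t^{-3\ga}D .
\]

Now let $s$ be early, and put $\tilde W(y)=\br y^\ga W(s,y)$. This function is radially decreasing, and $\|\tilde W\|_{L^1}+\sup|y|^3\tilde W\ls\br s^{-\ga}$. We claim that
\begin{equation}\label{yint}
\int\tilde W(y)\br\ell^{-1-\ga}dy\ls\br s^{-\ga}\big((1-\theta)\br s+\theta\br x\big)^{-1-\ga}.
\end{equation}
By rearrangement, the integral is at most $\int\tilde W|(1-\theta)y|^{-1-\ga}dy\ls\br s^{-\ga}((1-\theta)\br s)^{-1-\ga}$. It is also $O(\br s^{-\ga}\br{\theta x}^{-1-\ga})$. This is clear for the region $|\ell|\ge\theta|x|/2$. The complement of that region is a ball on which $|y|$ is comparable to the radius, and there we use the bound on $|y|^3\tilde W$. This proves \eqref{yint}.

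We use \eqref{transfer} and \eqref{yint} in two ways. First, splitting at $\theta=\frac12$ gives
\[
\int_s^t\br\tau^{-1-\ga}\big((1-\theta)\br s+\theta\big)^{-1-\ga}d\tau\ls\br s^{-1-2\ga}+t^{-\ga}\br s^{-1}\ls\br s^{-1-\ga}.
\]
Second, $(1-\theta)\br s+\theta\br x\ge\xi\br\tau$, where $\xi=\xi(t,x)$. We obtain
\begin{equation}\label{bil}
\int G_{t-s}(x-y)\tilde W\Theta_1\,dy\ls\br s^{-1-2\ga}D,\qquad\int G_{t-s}(x-y)\tilde W\Theta_2\,dy\ls\br s^{-3\ga}\xi^{-1-\ga}D .
\end{equation}
The first bound gives $|N^e|\ls\ep^2D\le\ep^2\br t^{2\ga}W$. By Lemma \ref{two}, the $x$-gradient of the integrand of $N$ is $O(\ep^2t^{-1}WG_{t-s}\Theta_2)$. So the second bound gives $|\nabla N^e|\ls\ep^2t^{-3\ga}\xi^{-1-\ga}D$, as required. Finally, the bound on the integrand of $j_N$ holds with an additional factor $|\bar v|+t^{-1}$, and $(|\bar v|+t^{-1})G(\bar v)\ls\xi^\ga\br y^\ga G(\bar v)$. The last assertion thus follows from the first bound in \eqref{bil}.
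\end{proof}

\subsection{The Shadow of the Body}

\begin{lemma}\label{bdry}
We can write $\rho_b=\rho_0+\rho_1$, where $\int_{|x'-x|\le1}|\rho_1(t,x')|\,dx'\ls AW(t,x)$ and, for almost all $x$ and $x'$,
\begin{equation}\label{holder}
|\rho_0(t,x)-\rho_0(t,x')|\ls A\br{x-x'}^{4\ga}\big(W(t,x)+W(t,x')\big).
\end{equation}
The contribution of an early time $s$ to $j_b$ is $O(A\br s^{-2+\ga}\xi^\ga D)$, and $\|j_b^l(t)\|_{L^{4/3}}\ls A\br t^{-7/4}$.
\end{lemma}

\begin{proof}
Since $|v^*-\bar v|\ls\br s^{-1}$, Corollary \ref{source} gives
\begin{equation}\label{aJ}
|a(s,y,v^*)|J\ls A\br s^{-2-\ga}\big(|\bar v|+\br s^{-1}\big)^{-1-\ga}G_{t-s}(x-y).
\end{equation}
Recall that $y$ is bounded. Let $s$ be late and $r=t-s$. The $L^{4/3}$ norm of the right side is $O(A\br t^{-2-\ga}r^{-3/4})$. Its integral over the unit ball about $x$ is $O(A\br t^{-2-\ga}\br r^{-2+\ga}\br x^{-1-\ga}G(x/\br t))$. Integrating in $r$, we get the bound on $j_b^l$, and we see that $\rho_b^l$ may be put into $\rho_1$.

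For early $s$, the right side of \eqref{aJ} is at most
\begin{equation}\label{early}
CA\br s^{-2-\ga}(\xi+\br s^{-1})^{-1-\ga}D\,G(x/t).
\end{equation}
For the current there is one more factor $\xi$, which proves the assertion about $j_b$. Let $t_*=t^{2\ga}$. The integral of \eqref{early} over $s\ge t_*$ is $O(AW)$, and we put it into $\rho_1$ too. Let $\rho_0$ be the contribution of $s\le t_*$. By \eqref{early},
\[
|\rho_0|\ls A\xi^{-\ga}D\,G(x/t)\ls At^{2\ga}\xi\,G(x/t)\,W .
\]
This implies \eqref{holder} if $t$ is bounded, or if $|x-x'|\ge\sqrt t$, or if neither point lies in the shell $t^{1-2\ga}\le|x|\le t^{1+\ga}$.

So assume that $t$ is large, $x$ lies in the shell and $|x-x'|\le\sqrt t$. For the rest of the proof, $\lessapprox$ hides a factor $Ct^{k\ga}$ with a numerical constant $k$ independent of $\ga$. We show that
\begin{equation}\label{gain}
|\rho_0(t,x)-\rho_0(t,x')|\lessapprox At^{-3-1/4}.
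\end{equation}
Since $W\gtrsim t^{-3-6\ga}$ in the shell, this gives \eqref{holder} once $\ga$ is fixed small enough.

The function $\rho_0$ is the density obtained by transporting $g(t_*)$ along the characteristics, with no regard for the body. Hence, as in \eqref{last},
\[
\rho_0(t,x)=\int_0^{t_*}\int_{\pa\Om(s)}a^+(s,y,v^*)\,\chi J\,dS\,ds,
\]
where now $\chi=1$ if the path avoids the body during $(s,t_*)$. We compare the paths from the same $(s,y)$ to $x$ and to $x'$. By Lemma \ref{two}, their positions and velocities on $[s,t_*]$ differ by $\lessapprox t^{-1/2}$. We have $|a^+|\ls AG$. We also have $|\nabla_va^+|\ls A\br sG$, because the derivative of $P(0)$ with respect to the velocity at time $s$ is $I+O(\ep\br s)$. Since $\Theta_2\ls1/|\bar v|\lessapprox1$, we have $|\nabla_xJ|\lessapprox t^{-4}$. Thus the set where both paths have $\chi=1$ contributes $\lessapprox At^{-3-1/2}$ to the difference.

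Consider the set where the path to $x$ has $\chi=1$ and the other has not. The opposite case is symmetric. By \eqref{alt}, the path to $x$ either has $|d|\lessapprox t^{-1/2}$ at the time $t_*$, or has a point where $|d|+|\dot d|\lessapprox t^{-1/2}$. In the second case, since $|\ddot d|\lessapprox1$, it stays in the layer $|d|\lessapprox t^{-1/2}$ for a time $t^{-1/4}$. Now $dv^{**}\ls t^{-3}dY(\tau)$ for every $\tau\le t_*+1$, and the layer has volume $\lessapprox t^{-1/2}$. By Fubini's theorem, the final velocities of all these paths form a set of measure $\lessapprox t^{-3-1/4}$. A path has only one last collision before $t_*$, so the same bound holds for the measure $\nu_+\chi J\,dS\,ds$. Since $|a^+|\ls A\nu_+$, \eqref{gain} follows.
\end{proof}

We call $\zeta$ a \emph{bump of size} $r\ge1$ if $r^3\zeta(r\,\cdot)$ lies in a fixed bounded subset of the Schwartz space. The derivatives of a bump are bumps of the same size.

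\begin{corollary}\label{Sest}
{\rm(i)} If $\zeta$ is a bump of size $r$, then $|\nabla\zeta*S(t)|\ls Ar^{-1/4}W(t+r,\cdot)$.

{\rm(ii)} The current $j_1=j_N+j_b^e$ satisfies $|j_1|\ls A\xi^\ga D$. If the solution is global, then $t^3j_1(t,t\,\cdot)$ converges weakly in $L^{4/3}$ to a limit $j_\infty$. For $\psi\in C_c(\R^3)$,
\begin{equation}\label{jinf}
\int\psi j_\infty\,dv=\int_0^\infty\int_{\pa\Om(s)}\int a\,P_\infty\psi(P_\infty)\,dv\,dS\,ds+O(\ep^2\|\psi\|_\infty),
\end{equation}
where $P_\infty=v+O(\ep)$ is the limiting velocity of the characteristic through $(s,y,v)$.
\end{corollary}

\begin{proof}
(i) Let $\Gamma(x)=\br x^{-10}$. The terms $N^l$, $\rho_1$ and $\one_\Om\int(f^\circ-M)dv$ have averages $O(AW)$ over unit balls, so they contribute $O(Ar^{-1}\Gamma_r*W)$. For $N^e$ the factor $r^{-1}$ is replaced by $\min(t^{2\ga}/r,t^{-\ga})\le r^{-1/3}$. For $\rho_0$ it is replaced by $r^{-1+4\ga}$: we subtract from $\rho_0$ its average over the ball of radius $r$ about $x$ and use \eqref{holder}. It remains to note that
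\[
\Gamma_r*W(t)\ls r^{2\ga}W(t+r).
\]
Indeed, the average of $W(t)$ over $\{|y|\le\varrho\}$, $\varrho\ge1$, is at most $C\varrho^{2\ga}$ times its value at $|y|=\varrho$. We apply this with $\varrho=\max(r,|x|/2)$, and use the monotonicity of $W$ for $|y|\ge\varrho$.

(ii) The bound follows from Lemmas \ref{nonlin} and \ref{bdry}, which also show that $j_N^l$ does not contribute to the limit. The contribution of a fixed $s$ to $\int j_b(t,x)\psi(x/t)\,dx$ is $\iint a\,P(t)\psi(Y(t)/t)\,dv\,dS$, and both $P(t)$ and $Y(t)/t$ tend to $P_\infty$. The same argument applies to $j_N$, with $E\cdot vM\,dy$ in place of $a\,dS$. The two lemmas provide a majorant that is integrable in $s$.
\end{proof}

\subsection{The Linear Response}

The next lemma is a version, for a smooth potential, of the Green function estimates in \cite{HNR,HW}.

\begin{lemma}\label{kernel}
We have
\begin{equation}\label{phi}
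\phi(t)=w*S(t)+\int_0^tK(t-s)*S(s)\,ds,
\end{equation}
where $K(t)$ is $\kappa^2(\lambda+t)^{-1}$ times a bump of size $\lambda+t$ with integral zero. For fixed $\kappa$ and $\lambda$, the functions $t^4K(t,t\,\cdot)$ converge in the Schwartz space as $t\to\infty$.
\end{lemma}

\begin{proof}
Let $\mathsf k(\tau)=\tau e^{-\tau^2/2}$. The Fourier transform of $\rho=\rho_L+S$ is
\[
\hat\rho(t,\eta)+\hat w(\eta)\int_0^t|\eta|\,\mathsf k(|\eta|(t-s))\,\hat\rho(s,\eta)\,ds=\hat S(t,\eta).
\]
For $b\ge0$ let $\mathsf r(\cdot,b)$ solve the Volterra equation $\mathsf r+b\,\mathsf k*\mathsf r=\mathsf k$. Then \eqref{phi} holds with $\hat K(t,\eta)=-\hat w^2|\eta|\,\mathsf r(t|\eta|,\hat w)$.

The Laplace transform $\tilde{\mathsf k}(z)$ is entire, and it is $O(|z|^{-2})$ for $\operatorname{Re}z\ge-1$. For $\operatorname{Re}z>0$ it equals $\int v_1^2(z^2+v_1^2)^{-1}M\,dv$, which is either nonreal or positive. On the imaginary axis, $\operatorname{Im}\tilde{\mathsf k}(iy)=-\sqrt{\pi/2}\,ye^{-y^2/2}$ and $\tilde{\mathsf k}(0)=1$. This is Penrose's condition \cite{Pe}. It implies that $|1+b\tilde{\mathsf k}|\ge c$ on a half-plane $\operatorname{Re}z\ge-c$, uniformly for bounded $b\ge0$. Shifting the contour of the inverse transform, we see that $\mathsf r$ and its $b$-derivatives decay exponentially. By the Volterra equation, so do their $\tau$-derivatives. By the Neumann series, $\mathsf r$ is an odd entire function of $\tau$. Hence $\mathsf r_0(\eta,b)=\mathsf r(|\eta|,b)/|\eta|$ is a Schwartz function of $\eta\in\R^3$ that depends smoothly on $b$, and
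\[
\hat K(t,\eta)=-\kappa^2t|\eta|^2\,\hat w_0(\lambda\eta)^2\,\mathsf r_0\big(t\eta,\kappa\hat w_0(\lambda\eta)\big).
\]
Both assertions follow on replacing $\eta$ by $\eta/(\lambda+t)$, since one of the numbers $\lambda/(\lambda+t)$ and $t/(\lambda+t)$ is at least $\frac12$.
\end{proof}

By Lemma \ref{kernel} and Corollary \ref{Sest}(i), for $0\le i\le3$,
\begin{equation}\label{close}
|\nabla^iE(t)|\ls\kappa A\Big(\lambda^{-1/4}+\int_0^t(\lambda+r)^{-5/4}dr\Big)W(t+\lambda,\cdot)\ls\delta\,(|U_0|+\ep)\,W(t,\cdot).
\end{equation}

\section{Proof of Existence and Asymptotic Behavior}

\begin{proof}[Proof of Theorem \ref{ThEx}]
Suppose that we have a solution on $[0,T]$ with an $\ep_0$-admissible field, and let $\ep$ be the least constant for which the field is admissible. By \eqref{close}, $\ep\le C\delta(|U_0|+\ep)$. If $\delta_0$ is small, then
\begin{equation}\label{eps}
\ep\le2C\delta|U_0|\le\ep_0/2 .
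\end{equation}
So Lemma \ref{local} can be applied repeatedly, starting from $t_0=0$. By Lemma \ref{decay}, the step $h$ is bounded below on bounded time intervals. Hence the solution is global, and it is unique by the last assertion of Lemma \ref{local}. The estimates are \eqref{eps} and Lemma \ref{decay}.
\end{proof}

From now on $A\ls|U_0|$, and in this section every error term $O(\cdot)$ contains a factor $|U_0|$, which we do not write. The body converges to a position $\Om_\infty$ at the rate $t^{-1-\ga}$. We denote the limits of $\MM(t)$ and $B(t)$ by $\MM_\infty$ and $B_\infty$.

\subsection{The Incident Particles}

Define
\[
H(t,y,v)=\int_0^t\pa_t\phi\big(\tau,y-(t-\tau)v\big)\,d\tau,\qquad z(t,y,k)=\int k(v)H(t,y,v)\,dv .
\]
To first order, $H$ is the energy that a particle has gained from the field. We estimate it only against test functions $k$, in the norm
\[
\|k\|=\|k\|_{(1)}+\|\nabla k\|_{(1)}+\sup_{|e|\le1}|e|^{-1/8}\|\nabla k(\cdot+e)-\nabla k\|_{(1)},\qquad\|\psi\|_{(r)}=\|\br{x/r}^3\psi\|_{L^4}.
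\]
This norm is finite for $(v\cdot n)_\pm M$ times a polynomial.

In the next lemma $y\in\pa\Om_\infty$, and $y(t)$ is the same material point at time $t$. The vectors $n$, $u=u_{U(t)}$ and $u_\Xi$ are taken at $y$, for the body $\Om_\infty$.

\begin{lemma}\label{lin}
We have $a(t,y(t),v)=a_L(t,y,v)+O(\br t^{-1}\br{tv}^{-2-2\ga}G)$, where
\[
a_L=(v\cdot n)_+M\Big[u\cdot\big(v+\sqrt{\pi/2}\,n\big)+\sqrt{2\pi}\,z\big(t,y,(v\cdot n)_-M\big)-H(t,y,v)\Big].
\]
Furthermore, with $k_{y,\Xi}=(v\cdot n)_-M\,u_\Xi\cdot(v-\sqrt{\pi/2}\,n)$,
\begin{equation}\label{ode}
\Xi\cdot(\MM_\infty\dot U+B_\infty U)=\int_{\pa\Om_\infty}z(t,y,k_{y,\Xi})\,dS+O(\br t^{-3-2\ga}).
\end{equation}
\end{lemma}

\begin{proof}
Call a term \emph{negligible} if it is $O(\br t^{-1}\br{tv}^{-2-2\ga}G)$. Its velocity moments are then $O(\br t^{-3-2\ga})$. Conversely, $\br t^{-3-2\ga}G$ is negligible.

Since $\phi(0)=0$, we have $\int_0^tv\cdot E(\tau,\ell(\tau))\,d\tau=H-\phi$. Also $|\phi|\ls\ep\br t^{-2-\ga}$, as we see by integrating $E$ from infinity. So for bounded $x$, \eqref{lines} gives $(|H|+|\nabla_xH|)G\ls\ep\br{tv}^{-2-\ga}G$. Next, $f^\circ=M\exp\int_0^tP\cdot E(\tau,Y)\,d\tau$. By \eqref{char}, its linearization has an error of at most $C\ep^2I_0I_1G$. Thus
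\begin{equation}\label{fo}
f^\circ=M(1-\phi+H)+O(\br{tv}^{-3-2\ga}G).
\end{equation}
The error becomes negligible when it is multiplied by $\nu$.

For incident particles, $a=0$ unless there is a precollision. If it occurs before $t/2$, then $\br{tv}\ls1$. If it occurs later, then $|\nu|\ls\br v\br t^{-1-\ga}$ by \eqref{preB}. In both cases $a$ is negligible, by Corollary \ref{source}. Therefore
\[
\sigma=1-\phi+\sqrt{\pi/2}\,u\cdot n+\sqrt{2\pi}\int\nu_-MH\,dv+O(\br t^{-3-2\ga}).
\]
We insert this and \eqref{fo} into $a^+$. Replacing $y(t)$ by $y$ and $\nu$ by $v\cdot n$ changes them by at most $C\br v\br t^{-1-\ga}$, and the resulting error is negligible. This proves the first assertion.

In \eqref{newton} we write $\nu f=\nu f^\circ+a$. The term $M(1-\phi)$ of \eqref{fo} contributes
\[
-\int_{\pa\Om(t)}(1-\phi)\,u_\Xi\cdot n\,dS=-\int_{\Om(t)}E\cdot u_\Xi\,dx,
\]
which cancels the volume force. What remains is $-\iint(u_\Xi\cdot v)[(v\cdot n)MH+a_L]\,dv\,dS$, up to $O(\br t^{-3-2\ga})$. Since $\int(v\cdot n)_+Mv\,dv=n/2$, this gives \eqref{ode}.
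\end{proof}

\subsection{A Duality Formula}

We have $z(t,y,k)=\int_0^t(k_{t-\tau}*\pa_t\phi(\tau))(y)\,d\tau$. We differentiate \eqref{phi}, using $S(0)=0$ and $\pa_tS=-\nabla\cdot j_S$. This gives
\begin{equation}\label{dual}
\begin{gathered}
z(t,y,k)=-\int_0^t\int\nabla\Psi(t-\tau,y-x)\cdot j_S(\tau,x)\,dx\,d\tau,\\
\Psi(r)=w*k_r+\int_0^rK(r')*k_{r-r'}\,dr'.
\end{gathered}
\end{equation}
Let $\Psi^*(r,x)$ be the supremum of $\sum_{i=1}^3|\nabla^i\Psi(r)|$ over a ball of fixed large radius about $x$. We write $\bar r=\lambda+r$.

\begin{lemma}\label{Psi}
Let $\|k\|\le1$.

{\rm(i)} $\|\Psi^*(r)\|_{(\bar r)}\ls\kappa\bar r^{-13/4}$.

{\rm(ii)} As $r\to\infty$, $r^4\nabla\Psi(r,r\,\cdot)$ converges in $\|\cdot\|_{(1)}$ to a limit $Z_k$, and $\|Z_k-\kappa\nabla k\|_{(1)}\ls\kappa^2$.

{\rm(iii)} For bounded $x$ and $|n|=1$, let $k^{r,q}(v)=(v\cdot n)_+M(v)\,v\cdot\nabla\Psi(r,x-qv)$. Then
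\[
\int_0^\infty\int_0^\infty\|k^{r,q}\|\,dq\,dr\ls\kappa\lambda^{-7/8}\le\delta .
\]
The same bound holds with $\int\br v|k^{r,q}|\,dv$ in place of $\|k^{r,q}\|$.
\end{lemma}

\begin{proof}
(i) Let $\zeta$ be a bump of size $r_1$, where $r_1+r_2=\bar r$. We claim that
\begin{equation}\label{conv}
\|\nabla(\zeta*k_{r_2})\|_{(\bar r)}\ls\bar r^{-13/4},
\end{equation}
with an additional factor $(r_1/\bar r)^{1/8}$ if $\int\zeta=0$. If $r_1\le r_2$, we put the derivative on $k$, and the additional factor comes from the last term of $\|k\|$. If $r_1\ge r_2$, we put it on $\zeta$. By Young's inequality the norm is then at most
\[
C\|\nabla\zeta\|_{(\bar r)}\|k\|_{L^1}+C\|\nabla\zeta\|_{L^1}\big\||x/\bar r|^3k_{r_2}\big\|_{L^4}\ls\bar r^{-13/4}.
\]
This proves the claim. By Lemma \ref{kernel}, for $1\le i\le4$,
\[
\|\nabla^i\Psi(r)\|_{(\bar r)}\ls\bar r^{-13/4}\Big(\kappa+\kappa^2\int_\lambda^{\bar r}\Big(\frac{r_1}{\bar r}\Big)^{1/8}\frac{dr_1}{r_1}\Big)\ls\kappa\bar r^{-13/4}.
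\]
The local embedding $W^{1,4}\subset L^\infty$ gives (i).

(ii) After rescaling, $w$ is $\kappa$ times an approximate identity, so the first term tends to $\kappa\nabla k$. In the second term put $r'=\vartheta r$. The rescaled integrand converges for each $\vartheta\in(0,1)$ by Lemma \ref{kernel}, and its norm is at most $C\kappa^2\vartheta^{-7/8}$ by \eqref{conv}.

(iii) We have $\nabla k^{r,q}=\one_{v\cdot n>0}\,\psi$, where $\psi$ is the gradient of $(v\cdot n)M\,v\cdot\nabla\Psi(r,x-qv)$. Put
\[
\Upsilon(v)=\br q^{-1}\br{qv}^2\Psi^*(r,-qv)G(v).
\]
Since $|v|\le\br v\br{qv}/\br q$, we have $|k^{r,q}|+|\psi|\ls\Upsilon$ and $|\nabla\psi|\ls\br q\Upsilon$. The weights in $v$ are absorbed by $G$. A translation by $e$ changes $\psi$ by at most $C\min(1,\br q|e|)\|\Upsilon\|_{L^4}$ in $L^4$. The indicator function changes only on the slab $|v\cdot n|\le|e|$, and the integral of $|\psi|^4$ over this slab is at most $C|e|\,\|\psi\|_{L^4}^3\|\nabla\psi\|_{L^4}$. So $\nabla k^{r,q}$ changes by at most $C\min(1,\br q|e|)^{1/4}\|\Upsilon\|_{L^4}$. By (i),
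\[
\|k^{r,q}\|\ls\br q^{1/8}\|\Upsilon\|_{L^4}\ls\kappa\br q^{-7/8}q^{-3/4}\min(\br q,\bar r)^2\,\bar r^{-13/4}.
\]
The integral over $q$ is at most $C\kappa\bar r^{-15/8}$, and the integral over $r$ gives the result. The last assertion follows from $|k^{r,q}|\ls\Upsilon$.
\end{proof}

\subsection{The Rate $t^{-3}$}

\begin{proof}[Proof of Theorem \ref{ThAs}]
The case $\kappa=0$ is contained in Lemma \ref{decay}. Let $y\in\Om_\infty$ and $\|k\|\le1$. For $t\le8$ we have $z=O(1)$ by \eqref{dual}, so let $t\ge8$. We write $z=z_1+z_2$, where $z_1$ is the contribution of $j_1$ to \eqref{dual}.

\emph{Step 1: the term $z_1$.} Put $\tau=\vartheta t$ and $r=t-\tau$, so that
\[
t^3z_1=-\int_0^1t^4\int\nabla\Psi(r,y-x)\cdot j_1(\tau,x)\,dx\,d\vartheta .
\]
We estimate the inner integral by H\"older's inequality and Lemma \ref{Psi}(i). For $\vartheta\le\frac12$ we use $\|j_1(\tau)\|_{L^{4/3}}=O(\tau^{-3/4})$. For $\vartheta\ge\frac12$ we use $j_1=O(t^{-3-\ga}\br x^\ga)$. We find that the $\vartheta$-integrand is $O(\kappa\vartheta^{-3/4}(1-\vartheta)^{\ga-1})$. For each $\vartheta$ it converges as $t\to\infty$, because one factor converges strongly (Lemma \ref{Psi}(ii)) and the other weakly (Corollary \ref{Sest}(ii)). Hence $t^3z_1=O(\kappa)$, and
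\begin{equation}\label{z1}
\lim_{t\to\infty}t^3z_1(t,y,k)=-\int_0^1(1-\vartheta)^{-4}\int Z_k\Big(\frac{-\vartheta v}{1-\vartheta}\Big)\cdot j_\infty(v)\,dv\,d\vartheta .
\end{equation}

\emph{Step 2: the term $z_2$.} The remaining current is $j_b^l+\one_\Om(u-\int vf^\circ dv)$. Its $L^{4/3}$ norm is $O(\br\tau^{-7/4})$, so the times $\tau\le t/2$ contribute $O(t^{-13/4})$. For $\tau\ge t/2$, the contribution of $j_b^l$ is
\[
-\int_{t/2}^t\int_{\tau/2}^\tau\int_{\pa\Om_\infty}\int a(s,y'(s),v)\,P(\tau)\cdot\nabla\Psi\big(t-\tau,y-Y(\tau)\big)\,dv\,dS_{y'}\,ds\,d\tau,
\]
where the characteristic starts at $(s,y'(s),v)$. Let $q=\tau-s$. Since $s\ge t/4$,
\[
|P(\tau)-v|\ls t^{-1-\ga}\br{tv}^{-1},\qquad|Y(\tau)-y'-qv|\ls t^{-1-\ga}+t^{-\ga}\br{tv}^{-1}.
\]
We replace $P$ by $v$ and $Y$ by $y'+qv$. This changes the integrand by at most $Ct^{-1-\ga}\br v|a|\,\Psi^*(r,-qv)$. Then we replace $a$ by $a_L$. By Corollary \ref{source} and Lemma \ref{lin}, the total change is
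\[
O\big(t^{-3-2\ga}|v|^{-1-2\ga}G(v)\,\Psi^*(r,-qv)\big).
\]
Its integral is $O(t^{-3-2\ga})$, because Lemma \ref{Psi}(i) and H\"older's inequality give
\[
\int_0^\infty\int|v|^{-1-2\ga}G\,\Psi^*(r,-qv)\,dv\,dq=C\int\Psi^*(r,x)|x|^{-2}dx\ls\kappa\bar r^{-3}.
\]
In the volume term we use \eqref{fo} and replace $\Om(\tau)$ by $\Om_\infty$, with an error of the same size. We arrive at
\begin{align}
z_2={}&-\int_0^{t/2}\int_0^{(t-r)/2}\int_{\pa\Om_\infty}\int a_L(t-r-q,y',v)\,v\cdot\nabla\Psi(r,y-y'-qv)\,dv\,dS_{y'}\,dq\,dr\notag\\
&-\int_0^{t/2}\int_{\Om_\infty}\nabla\Psi(r,y-y')\cdot\big[u(t-r,y')-z(t-r,y',vM)\big]dy'dr+O(t^{-3-2\ga}).\label{z2}
\end{align}
By the form of $a_L$, the integrals in \eqref{z2} are superpositions of values of $U$ and of $z(\cdot,y',k')$ at times in $[t/4,t]$. Here $k'$ is a component of $vM$, or $(v\cdot n)_-M$, or $k^{r,q}$. The coefficients do not depend on $t$. By Lemma \ref{Psi}(i) and (iii), their total weight, including the norms $\|k'\|$, is at most $C\delta$.

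\emph{Step 3: conclusion.} Let $\mathcal Z(T)$ be the supremum of $\br t^3|z(t,y,k)|$ over $t\le T$, $y\in\Om_\infty$ and $\|k\|\le1$. It is finite. The matrices in \eqref{ode} are positive definite, so $\br t^3|U(t)|\ls|U_0|+\mathcal Z(T)$ for $t\le T$. Steps 1 and 2 give $\mathcal Z(T)\le C|U_0|+C\delta\mathcal Z(T)$. If $\delta_0$ is small, both $\br t^3z$ and $\br t^3U$ are therefore $O(1)$.

For a function $\psi(t)$ let $\mathcal O(\psi)=\limsup_{t,t'\to\infty}|t^3\psi(t)-t'^3\psi(t')|$. Let $\mathcal O^*$ be the supremum of $\mathcal O(z(\cdot,y,k))$ over $y\in\Om_\infty$ and $\|k\|\le1$. It is finite, and $\mathcal O(U)\le C\mathcal O^*$ by \eqref{ode}. By Step 1, $\mathcal O(z_1)=0$. In \eqref{z2}, the ratio $t/(t-r-q)$ is at most $4$ and tends to $1$ for fixed $r$ and $q$. So Fatou's lemma gives $\mathcal O^*\le C\delta\mathcal O^*$, and $\mathcal O^*=0$. Thus $t^3z$ and $t^3U$ converge.
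\end{proof}

\section{The Coefficient and an Example}

\begin{proof}[Proof of Theorem \ref{ThCo}]
It suffices to consider a sequence of data with $\kappa>0$, $\kappa+|U_0|\to0$ and $U_0/|U_0|\to\hat U$. Define
\[
k_\Xi(v)=M(v)\int_{\pa\Om}(v\cdot n)_+\,u_\Xi\cdot\big(v+\sqrt{\pi/2}\,n\big)\,dS .
\]

We first find $j_\infty$. By \eqref{eps}, $\ep=o(|U_0|)$. The body moves by at most $C|U_0|$. By \eqref{preB}, a particle with a precollision has $|\nu|\ls\br v|U_0|$, so \eqref{R} gives $\sup\mathcal R=o(|U_0|)$. By \eqref{rem} and Lemma \ref{fict}, $U(t)/|U_0|$ tends to $\hat U(t)=\exp(-t\MM(0)^{-1}B)\hat U$, and almost everywhere
\[
a/|U_0|\to(v\cdot n)_+M\,u_{\hat U(t)}\cdot\big(v+\sqrt{\pi/2}\,n\big).
\]
Corollary \ref{source} gives an integrable majorant. Put $\Xi'=\int_0^\infty\hat U(t)\,dt=B^{-1}\MM(0)\hat U$. By \eqref{jinf}, $j_\infty/|U_0|$ converges weakly to $v\,k_{\Xi'}(v)$. It is bounded by $C|v|^\ga\br v^{-3-3\ga}$.

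Next we let $t\to\infty$ in \eqref{z2} and \eqref{ode}. Since $|t^3z_1|\ls\kappa|U_0|$, the limits of $t^3z$ and $t^3U$ are at most $C\kappa|U_0|$, and the limit of $t^3z_2$ is at most $C\kappa^2|U_0|$. With an error of the latter size we may replace $Z_k$ by $\kappa\nabla k$ in \eqref{z1}. Along our sequence, $B_\infty\to B$ and $\int_{\pa\Om_\infty}k_{y,\Xi}(v)\,dS\to-k_\Xi(-v)$, the gradients converging in $\|\cdot\|_{(1)}$. We pass to the limit in \eqref{z1}, using the majorant of Step 1, and substitute $\beta=\vartheta/(1-\vartheta)$. Since $k_\Xi(0)=0$,
\begin{align*}
\lim\frac{\Xi\cdot B\Lambda}{\kappa|U_0|}&=-\int k_{\Xi'}(v)\int_0^\infty(1+\beta)^2\,\pa_\beta\big[k_\Xi(\beta v)\big]d\beta\,dv\\
&=2\int\int_0^\infty(1+\beta)\,k_\Xi(\beta v)\,k_{\Xi'}(v)\,d\beta\,dv=:\Xi\cdot Q\Xi'.
\end{align*}
This is the asserted expansion.

In polar coordinates,
\[
\Xi\cdot Q\Xi'=2\int_{S^2}\big[p_0(\Xi)p_1(\Xi')+p_1(\Xi)p_0(\Xi')\big]de,
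\]
where $p_i(\Xi)=\int_0^\infty r^ik_\Xi(re)\,dr$. Explicitly,
\[
p_0=\frac1{4\pi}\int_{\pa\Om}(e\cdot n)_+\,u_\Xi\cdot(e+n)\,dS,\qquad p_1=\frac1{(2\pi)^{3/2}}\int_{\pa\Om}(e\cdot n)_+\,u_\Xi\cdot\Big(2e+\frac\pi2n\Big)dS .
\]
So $Q$ is symmetric. Let $b_1=e\int(e\cdot n)_+dS$ and $b_2=\int(e\cdot n)_+n\,dS$. Then $b_1\cdot b_2>0$. The trace of the translational block of $Q$ is a positive multiple of $\int_{S^2}(b_1+b_2)\cdot(2b_1+\frac\pi2b_2)\,de$, which is positive. Hence $Q\ne0$. The ball is treated in the following example.
\end{proof}

\begin{example}\rm
Let $\Om$ be the unit ball centered at its center of mass. By symmetry, $B$ and $Q$ do not couple translations with rotations, and they act on translations as scalars. Lemma \ref{fict} gives $B=\frac13\sqrt{2\pi}\,(8+\pi)$. Since $b_1=\pi e$ and $b_2=\frac{2\pi}3e$, we have
\[
p_0=\frac5{12}\,\Xi_1\cdot e,\qquad p_1=\frac{6+\pi}{6\sqrt{2\pi}}\,\Xi_1\cdot e,\qquad Q=\frac{16\pi}3\cdot\frac5{12}\cdot\frac{6+\pi}{6\sqrt{2\pi}}.
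\]
Therefore
\[
\frac Q{B^2}=\frac{5(6+\pi)}{3\sqrt{2\pi}\,(8+\pi)^2}\approx0.049 .
\]
The sign is positive: at late times the gas carries the ball along in the direction in which it was thrown.
\end{example}

\end{document}
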